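# Oracle Estimation of the Facets of a High Dimensional Simplex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of an unknown simplex in $\mathbb R^d$ from uniformly distributed points, observed exactly or with Gaussian noise of known covariance. Let $\sigma$ be the size of the noise relative to the spread of the simplex. We show that the sample size needed for total variation error $\varepsilon$ is, up to absolute constants,
$$\frac{d^2}{\varepsilon}+\frac{d^3(\sigma+\sigma^6)}{\varepsilon^2},$$
and that a polynomial-time estimator attains it. The estimator freezes a crude moment-based fit and re-estimates each facet by one linear program. Without noise, and with polynomially many observations, a variant has an exact oracle property: each facet coincides with the maximum likelihood estimator that knows all the other facets. This variant returns the minimum-volume enclosing simplex with probability approaching one, although that simplex is NP-hard to compute in the worst case. For fixed $d$, its error has a Gamma limit law.

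## 1 Introduction

This paper is about estimating a simplex $S\subset\mathbb R^d$ from $n$ independent copies of
$$Y=X+\xi,\qquad X\sim\mathrm{Uniform}(S),\qquad \xi\sim N(0,\Sigma),\tag{1.1}$$
where $X$ and $\xi$ are independent and $d$ may be large. The noiseless case $\Sigma=0$ is included. The model is a basic one in unmixing, where the vertices are pure spectra or cell types and each observation is a random mixture of them. The loss $\mathrm{TV}(S,S')$ is the total variation distance between the uniform laws on $S$ and $S'$.

Frieze, Jerrum and Kannan (1996) asked whether a simplex can be learned in polynomial time, and Anderson, Goyal and Rademacher (2013) showed that it can. Their guarantee rests on sample moments, whose error is of order $n^{-1/2}$. Without noise, the maximum likelihood estimator is the minimum-volume enclosing simplex of Craig (1994). Najafi et al. (2021) proved that it needs only $O(d^2\varepsilon^{-1}\log(d/\varepsilon))$ observations, but computing it is NP-hard (Packer, 2002). For noisy data, Saberi et al. (2023, 2025) gave an exponential-time procedure whose sample bound contains a factor exponential in $d/\mathrm{SNR}^2$, where SNR is a signal-to-noise ratio. Their lower bound is of order $d/\varepsilon$, plus a term quadratic in the noise level.

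These results leave two questions: what is the optimal sample size, and can it be attained in polynomial time? We answer both, for every $d\ge3$ and every noise level.

Our method adapts an idea of Lee, Liao, Seo and Shin (2018) from change point regression. They freeze a crude estimate of the regression coefficients and then re-estimate the threshold. Moving the threshold affects only nearby observations, so the first-step error enters the criterion multiplied by a second small quantity (see the proof of their Theorem 4.3). The threshold is therefore estimated as if the coefficients were known. A facet is a threshold at which the density jumps, and the rest of the simplex plays the part of the coefficients. The corresponding product bound is (A.4) below.

The results closest to ours are those of Najafi et al. (2021) and Saberi et al. (2025). We go beyond them in four ways. First, our estimator runs in polynomial time. Second, in the noiseless case we remove the logarithm from the upper bound and raise the lower bound by a factor $d$, so that the two match. Third, we find the exact dependence on the noise, which is polynomial. Fourth, we obtain an oracle property and a limit distribution. In one respect we assume more: our noise covariance is known, whereas Saberi et al. (2025) allow an unknown variance.

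Section 2 defines the estimators and Section 3 analyzes the first step. Section 4 gives the minimax rate, Section 5 gives the oracle property, and Section 6 concludes. Appendix A contains the proofs.

**Notation.** We put $m=d+1$ and $u_-=\max(-u,0)$. We write $|\cdot|$ for the Euclidean norm, $|\cdot|_q$ for the $\ell_q$ norm, and $\mathbf 1$ for a vector of ones. The letters $c,C$ and the symbols $\lesssim,\asymp$ refer to absolute positive constants. The mean and covariance of $X$ are $\mu$ and $\Omega$, and $|v|_\Omega=|\Omega^{-1/2}v|$. For affine functions, $\|f\|^2=\mathbb Ef(X)^2$ and $\langle f,g\rangle_\Sigma=\nabla f^T\Sigma\nabla g$. A cubic form $T$ is identified with its symmetric trilinear form, and $\|T\|=\sup_{|v|=1}|T(v)|$, which equals the trilinear norm. The standard normal density and distribution function are $\varphi$ and $\Phi$. We abbreviate "with probability approaching one" to w.p.a.1.

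## 2 Estimators

### 2.1 Definitions

Let $\ell=(\ell_1,\dots,\ell_m)$ be $m$ times the barycentric coordinates of $S$. Then $S=\{\ell\ge0\}$ and $\ell_j(\mu)=1$. The vector $\ell(X)$ has the law of $mE/\mathbf 1^TE$, where $E$ has $m$ independent standard exponential entries, and this ratio is independent of $\mathbf 1^TE$. Let $c_j$ be the centroid of the facet on which $\ell_j=0$.

In the *standard coordinates* $x=\Omega^{-1/2}(X-\mu)$ the simplex is regular, and
$$\ell_j=1+\kappa u_j^Tx,\qquad c_j=-u_j/\kappa,\qquad \kappa^2=d/(d+2),\tag{2.1}$$
for unit vectors with $u_j^Tu_k=-1/d$ when $j\ne k$. The vectors $o_j=(\sqrt{d/m}\,u_j,\,1/\sqrt m)$ form an orthonormal basis of $\mathbb R^m$. If $\mathbf 1^Tw=0$, the exponential representation gives
$$\mathbb E(w^T\ell(X))^3=\frac{2m^2}{(m+1)(m+2)}\sum_jw_j^3 .$$
Hence, with $\gamma=(d+3)/\{2\sqrt{(d+1)(d+2)}\}$,
$$\gamma\,\mathbb E(v^Tx)^3+\frac{3s|v|^2+s^3}{\sqrt m}=\sum_{j=1}^m\{o_j^T(v,s)\}^3,\qquad (v,s)\in\mathbb R^d\times\mathbb R.\tag{2.2}$$

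Assume $\Sigma\preceq\sigma^2\Omega$. Split the sample into three nearly equal parts, and let $K$ be a large absolute constant.

**Step 1.** From the first part, compute the sample mean $\breve\mu$, and let $\breve\Omega$ be the sample covariance minus $\Sigma$. On the second part, put $y_i=\breve\Omega^{-1/2}(Y_i-\breve\mu)$. Define $\breve T$ as the left side of (2.2), with the expectation replaced by the average of $(v^Ty_i)^3$. Repeat the following $\lceil Km^6\log n\rceil$ times.

1. Draw $g\sim N(0,I_m)$, and take both unit eigenvectors $\pm o$ for the largest eigenvalue of $\breve T(g,\cdot,\cdot)$.
2. Discard a vector $o$ if $\breve T(o)<0.95$.
3. Apply $o\mapsto\breve T(o,o,\cdot)/|\breve T(o,o,\cdot)|$ to each survivor $\lceil\log_2n\rceil$ times.

Keep a maximal $1/2$-separated subset of the results. Normalize the first $d$ coordinates of each to obtain unit vectors $\breve u_j$, and set
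$$\breve\ell_j(y)=1+\kappa\breve u_j^T\breve\Omega^{-1/2}(y-\breve\mu),\qquad \breve c_j=\breve\mu-\breve\Omega^{1/2}\breve u_j/\kappa .$$

The second step holds these quantities fixed and optimizes over one affine function $f$ at a time.

**Step 2a (for minimax estimation).** If $\sigma>1$, put $\hat\ell_j=\breve\ell_j$. Otherwise let $b=\sigma+Kd/n$ and $s_j^2=b^2+\langle\breve\ell_j,\breve\ell_j\rangle_\Sigma$. With $V\sim m\,\mathrm{Beta}(1,d)$, define
$$\breve g_j(f)=\mathbb E[\Phi(-V/s_j)]f(\breve c_j)+\mathbb E[V\Phi(-V/s_j)]\{f(\breve\mu)-f(\breve c_j)\}-\frac{\mathbb E\varphi(V/s_j)}{s_j}\langle f,\breve\ell_j\rangle_\Sigma .$$
Draw independent $\zeta_i\sim N(0,1)$. With $\mathbb P_n$ the average over the third part, let
$$\hat\ell_j\in\operatorname*{argmin}_{f:\,f(\breve\mu)=1}\ \mathbb P_n\{f(Y)+b\zeta\}_-+\breve g_j(f).\tag{2.3}$$

**Step 2b (for noiseless data).** Using all observations, let
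$$\tilde\ell_j\in\operatorname*{argmin}\{f(\breve c_j):\ f(\breve\mu)=1,\ f(Y_i)\ge0\text{ for all }i\le n\}.\tag{2.4}$$

The estimators are $\hat S=\bigcap_j\{\hat\ell_j\ge0\}$ and $\tilde S=\bigcap_j\{\tilde\ell_j\ge0\}$. If a step is undefined or the output is not a simplex, an arbitrary simplex is returned.

**Remark 2.1.** The computation consists of polynomially many arithmetic operations, eigendecompositions and one-dimensional integrals, followed by $m$ linear programs of polynomial size.

**Remark 2.2.** Step 1 combines known devices. These are third moments and the passage to $\mathbb R^{d+1}$ (Anderson et al., 2013), Gaussian contractions (Ma, Shi and Steurer, 2016), and tensor power iteration (Anandkumar et al., 2014). Updating one facet at a time by linear programming appears, as a local search method, in Chan et al. (2009). Programs (2.3) and (2.4) are related to extremal quantile regression (Smith, 1994; Chernozhukov, 2005).

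### 2.2 Comparison of Estimators in Step 2

Step 2b finds the face of the convex hull of the data that is hit by the ray from $\breve\mu$ through $\breve c_j$. Step 2a lets a fraction of order $b$ of the observations fall on the wrong side, and $\breve g_j$ estimates their expected contribution to the gradient. Step 2a is optimal at every sample size and noise level. Step 2b is restricted to noiseless data, but it reproduces the maximum likelihood estimator exactly.

## 3 Consistency of the First Step

**Assumption 1 (Setting).** The observations are independent copies of (1.1), $d\ge3$, and $S$ has nonempty interior. The matrix $\Sigma$ and a number $\sigma\ge0$ with $\Sigma\preceq\sigma^2\Omega$ are known.

No further condition is placed on the shape of $S$. Write $\bar\sigma=\max(\sigma,1)$.

**Theorem 3.1 (First-Step Rate).** *Let Assumption 1 hold, $1\le t\le\log n$, and $n\ge C\bar\sigma^6td^2$. With probability at least $1-e^{-t}$, Step 1 returns exactly $m$ vectors and, after relabeling,*
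$$\eta:=|\breve\mu-\mu|_\Omega+\max_j\{\|\breve\ell_j-\ell_j\|+|\breve c_j-c_j|_\Omega\}\lesssim\bar\sigma^3\Big(\sqrt{\frac{td}n}+\frac{td^2}n\Big).$$

For small $\sigma$ this rate is far from optimal. Its role is to make $\eta$ small as soon as $n$ is a large multiple of $d^2$.

## 4 Properties: Case I. Arbitrary Noise

The second step improves the error of each facet.

**Theorem 4.1 (Improved Rate for the Facets).** *Let Assumption 1 hold, $\sigma\le1$, and $n\ge C(d^2+\sigma d^3)$. With probability at least $0.9$,*
$$\max_j\Big\|\hat\ell_j-\frac{\ell_j}{\ell_j(\breve\mu)}\Big\|\lesssim\frac dn+\sqrt{\frac{\sigma d}n}.$$

The main result concerns the rate
$$\varepsilon_n=\min\Big\{1,\ \frac{d^2}n+\sqrt{\frac{d^3(\sigma+\sigma^6)}n}\Big\}.$$

**Theorem 4.2 (Minimax Rate).** *Let $d\ge3$, $n\ge1$ and $\sigma\ge0$.*

*(i) Under Assumption 1, $\mathbb P\{\mathrm{TV}(\hat S,S)\le C\varepsilon_n\}\ge0.9$.*

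*(ii) There is a matrix $\Sigma$ such that, for every estimator $S^*$, some $S$ satisfying Assumption 1 has $\mathbb P\{\mathrm{TV}(S^*,S)\ge c\varepsilon_n\}\ge1/3$.*

For $\varepsilon$ below an absolute constant, solving for $n$ gives the sample size stated in the abstract. Part (ii) places no limit on computation, so polynomial time costs at most a constant factor. Noise leaves the order of the sample size unchanged exactly when $\sigma\lesssim\varepsilon/d$.

## 5 Properties: Case II. No Noise

Consider an oracle who knows the halfspaces $\{\ell_k\ge0\}$ for $k\ne j$. Its maximum likelihood estimator of the remaining facet is the hyperplane that closes off a simplex of least volume containing the data. We call this the $j$th *oracle hyperplane*.

**Theorem 5.1 (Oracle Estimation of the Facets).** *Let $\Sigma=0$ and $n\to\infty$, with $3\le d\le n^{1/17}$.*

*(i) W.p.a.1, $\{\tilde\ell_j=0\}$ is the $j$th oracle hyperplane for every $j$.*

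*(ii) W.p.a.1, $\tilde S$ is the unique simplex of minimum volume containing the data.*

*(iii) If $d$ is fixed, $n\,\mathrm{TV}(\tilde S,S)$ converges in distribution to the Gamma law with shape $d(d+1)$ and scale one.*

Thus the first-step error, although much larger than the final error, has no effect at all on the output. The limit in (iii) is free of unknown parameters and gives a confidence bound for the loss. We have not optimized the exponent $17$.

## 6 Conclusions

Freezing a crude fit and re-estimating the discontinuities yields a polynomial-time estimator of a simplex that is minimax optimal jointly in the sample size, the dimension and the noise level. Our results do not cover unknown noise covariance or nonuniform mixing weights, and they do not identify the exact minimax constant.

## Appendix A Proofs of Theorems

### A.1 Useful Lemmas

We use the following standard facts.

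**(F1)** If $W$ is a real log-concave variable and $\mathbb P(|W|\le a)\ge2/3$, then $\|W\|_{L^p}\lesssim pa$ for $p\ge1$. Also, $\mathbb P\{W\ge\mathbb EW+c\,\mathrm{sd}(W)\}\ge c$. See Lovász and Vempala (2007).

**(F2)** If $y\in\mathbb R^d$ is log-concave and $\mathbb Eyy^T\preceq I$, then $(\mathbb E|y|^p)^{1/p}\lesssim\sqrt d+p$ (Paouris, 2006).

**(F3)** Consider $N$ independent points with a common law and a class of sets of VC dimension $k$. For fixed $p>0$ and $N\ge C_pk$, with probability at least $1-e^{-c_pN}$, every set of probability at least $p$ contains at least $pN/2$ points. With probability at least $1-1/N$, every set of probability at least $Ck\log N/N$ contains a point (Vapnik and Chervonenkis, 1971; Haussler and Welzl, 1987).

**(F4)** Let $M_i$ be $N$ independent copies of a symmetric $d\times d$ matrix with $\|M_i\|\le B$ and $\|\mathbb EM_i^2\|\le v$. With probability at least $1-2de^{-u}$, their average is within $C(\sqrt{vu/N}+Bu/N)$ of its mean (Tropp, 2012).

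The exponential representation gives
$$\|w^T\ell\|^2=\frac m{m+1}\{|w|^2+(\mathbf 1^Tw)^2\}.\tag{A.1}$$

**Lemma A.1.** *Let $\Delta$ be an $m\times m$ matrix whose rows satisfy $|\Delta_j|+|\Delta_j^T\mathbf 1|\le r\le c/m$. Then $S'=\{(I+\Delta)\ell\ge0\}$ is a simplex and $\mathrm{TV}(S,S')\lesssim mr$. If also $\Delta\mathbf 1=0$, then*
$$\mathrm{TV}(S,S')\ge c\sum_j|\Delta_j|-C\sum_j|\Delta_{jj}|-C(mr)^2 .$$

*Proof.* Put $w^T=\mathbf 1^T(I+\Delta)^{-1}$. From $(w-\mathbf 1)^T=-w^T\Delta$ we get $|w-\mathbf 1|\lesssim mr$ and $|\mathbf 1^T(w-\mathbf 1)|\lesssim mr$. In particular $w>0$, so the section of the cone $\{z:(I+\Delta)z\ge0\}$ by $\{\mathbf 1^Tz=m\}$ is a simplex. Integrating $e^{-\mathbf 1^Tz}$ over this cone gives
$$\frac{\mathrm{vol}\,S'}{\mathrm{vol}\,S}=\Big\{\det(I+\Delta)\prod_jw_j\Big\}^{-1}=1+O(mr).$$

Next, $\mathbb P(X\notin S')=\mathbb P(\bigcup_jF_j)$, where
$$F_j=\{(1+\Delta_{jj})E_j<W_j\},\qquad W_j=-\sum_{k\ne j}\Delta_{jk}E_k .$$
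We have $\mathbb P(F_j)\lesssim\mathbb E|W_j|\lesssim r$. The upper bound follows from $\mathrm{TV}=1-\mathrm{vol}(S\cap S')/\max(\mathrm{vol}\,S,\mathrm{vol}\,S')$.

If $\Delta\mathbf 1=0$, then $\mathbb EW_j=\Delta_{jj}$, and (F1) gives $\mathbb P(F_j)\ge c|\Delta_j|-C|\Delta_{jj}|$. On $F_j\cap F_k$ we have $E_j+E_k\le2(|W_j'|+|W_k'|)$, where the primed sums omit both indices. Hence $\mathbb P(F_j\cap F_k)\lesssim r^2$. Bonferroni's inequality and $\mathrm{TV}\ge\mathbb P(X\notin S')$ finish the proof. ∎

### A.2 Proof of Theorem 3.1

**Step 1: Moments.** Let $y$ be as in (F2), and truncate at $|y|\le L=C(\sqrt d+\log n)$. With probability at least $1-n^{-3}$ this changes no observation, and it changes moments of order at most three by $O(1/n)$.

For $|v|=1$ and $k\le3$, (F1) shows that the truncated $(v^Ty)^k$ has $p$th absolute moment at most $Cp!\,(CL^{k-1})^{p-2}$ for $p\ge2$. Apply Bernstein's inequality on a $1/10$-net of the sphere. Outside an event of probability $e^{-5td}$, the empirical $k$th moment form then has error
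$$\lesssim\sqrt{td/n}+tdL^{k-1}/n .$$
Under our hypotheses this is $O(\sqrt{td/n})$ for $k\le2$, and $O(\sqrt{td/n}+td^2/n)$ for $k=3$.

The vector $Y$ is log-concave. Applying the bound to $\Omega^{-1/2}(Y-\mu)/(2\bar\sigma)$ gives
$$\breve\Omega^{-1/2}\Omega^{1/2}=Q(I+F),\qquad\|F\|\lesssim\bar\sigma^2\sqrt{td/n},\qquad|\breve\mu-\mu|_\Omega\lesssim\bar\sigma\sqrt{td/n},$$
with $Q$ orthogonal.

Condition on the first part of the sample. Replace $u_j$ by $Qu_j$ in the definition of $o_j$, and let $T=\sum_jo_j^{\otimes3}$. Gaussian noise does not change centered third moments, so (2.2) gives
$$\|\mathbb E\breve T-T\|\lesssim\|F\|+\bar\sigma^2|\breve\mu-\mu|_\Omega\lesssim\bar\sigma^3\sqrt{td/n}.\tag{A.2}$$
The case $k=3$, applied to the second part, now yields
$$\epsilon:=\|\breve T-T\|\lesssim\bar\sigma^3(\sqrt{td/n}+td^2/n),\qquad\epsilon\le0.01 .$$

**Step 2: Every $o_j$ is found.** Call $g$ good for $j$ if
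$$o_j^Tg\ge3\sqrt{\log m},\qquad\max_{k\ne j}o_k^Tg\le2\sqrt{\log m},\qquad|g|\le C\sqrt m .$$
This event has probability at least $cm^{-5}$. So every $j$ has a good draw with probability at least $1-n^{-2}$. Fix one for each $j$, and let $\bar g$ be its first $d$ coordinates. These draws are independent of the second part of the sample.

Apply (F4) to $(\bar g^Ty_i)y_iy_i^T$, truncated at $|y_i|\le C\bar\sigma L$ and $|\bar g^Ty_i|\le C\bar\sigma|g|\log n$. The variance parameter is $O(\bar\sigma^6d|g|^2)$. Together with (A.2), we obtain, outside an event of probability $e^{-t}/(10m)$,
$$\|(\breve T-T)(g,\cdot,\cdot)\|\lesssim\bar\sigma^3\sqrt m\Big(\sqrt{\frac{td\log m}n}+\frac{tL^2\log n\log m}n\Big).$$
The hypothesis on $n$ makes the left side at most $0.01\sqrt{\log m}$. The top eigengap of $T(g,\cdot,\cdot)$ is at least $\sqrt{\log m}$. By the Davis–Kahan inequality, one of the two eigenvectors makes an acute angle with $o_j$ whose sine is at most $0.02$. That vector survives the test.

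**Step 3: Every survivor converges.** A survivor $o$ has $\max_jo_j^To\ge T(o)\ge0.94$. Its angle $\theta$ to the nearest $o_j$ therefore satisfies $\tan\theta\le0.37$. One iteration gives
$$\tan\theta'\le\frac{\sin^2\theta+\epsilon}{\cos^2\theta-\epsilon}\le\tfrac12\tan\theta+2\epsilon.\tag{A.3}$$
The final angle is at most $4\epsilon+1/n$. Thus exactly one vector is kept for each $j$, and $|\breve u_j-Qu_j|\lesssim\epsilon+1/n$. The theorem follows from (2.1). ∎

### A.3 Proof of Theorem 4.1

Condition on the event of Theorem 3.1 with $t=3$, and use standard coordinates. We may assume that $\eta$ is a small constant and $b\le2$. Fix $j$ and put
$$a=1/\ell_j(\breve\mu)=1+O(\eta),\qquad\ell^*=a\ell_j,\qquad V=\ell_j(X).$$
The density of $V$ is at most one, and is at least $c$ on $[0,1]$. We can write
$$X=c_j+V(\mu-c_j)+(1-V/m)Z,$$
where $c_j+Z$ is uniform on the facet and independent of $V$. The covariance of $Z$ is $\kappa^{-2}(I-u_ju_j^T)$. Also,
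$$U:=\ell^*(Y)+b\zeta=aV+sN,\qquad s^2=b^2+\langle\ell^*,\ell^*\rangle_\Sigma\asymp b^2,$$
where $N$ is standard normal and independent of $X$.

For an affine $f$ with $\|f\|=1$ and gradient $w$, it follows that
$$f(Y)=f(c_j)+(1-V/m)w^TZ+Vw^T(\mu-c_j)+\rho N+N'.$$
Here $|\rho|\le1$, and $N'$ is centered Gaussian with variance at most one, independent of $(V,Z,N)$.

**Step 1: The effect of freezing.** Let $g(f)=\mathbb E[f(Y)1\{U<0\}]$. Gaussian integration by parts gives, with $\theta=a/s$,
$$g(f)=\mathbb E[\Phi(-\theta V)]f(c_j)+\mathbb E[V\Phi(-\theta V)]\{f(\mu)-f(c_j)\}-s^{-1}\mathbb E[\varphi(\theta V)]\langle f,\ell^*\rangle_\Sigma .$$
Since $V$ has bounded density, the three expectations and their derivatives in $\log\theta$ are $O(b)$. Moreover $|s_j-s|\lesssim\sigma\eta$, so $\theta s_j=1+O(\eta)$. Finally, $|\langle f,f'\rangle_\Sigma|\le\sigma^2\|f\|\|f'\|$. Comparing with the definition of $\breve g_j$, we obtain
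$$|\breve g_j(f)-g(f)|\lesssim b\,\eta\,\|f\|.\tag{A.4}$$

**Step 2: The linear term.** On $\{U<0\}$ we have $V\le s|N|/a$. The decomposition of $f(Y)$ and (F1) give
$$\mathbb E[|f(Y)|^p1\{U<0\}]\le bC^pp!\qquad\text{for }\|f\|=1,\ p\ge2 .$$
Bernstein's inequality on a net shows that, outside an event of probability $e^{-5d}$,
$$\sup_{\|f\|=1}|\mathbb P_nf(Y)1\{U<0\}-g(f)|\lesssim\sqrt{bd/n}+d/n\lesssim\sqrt{bd/n}.\tag{A.5}$$

**Step 3: Curvature.** We use the small-ball method of Mendelson (2015). Let $\sqrt{bd/n}\le r\le b$, $\|f\|=1$ and $f(\breve\mu)=0$. Then $|f(\mu)|\le\eta$, so (2.1) gives $|f(c_j)|+\mathrm{sd}(w^TZ)\gtrsim1$. Choose $\varsigma\in\{\pm1\}$ with $\varsigma f(c_j)\ge0$. For a small constant $c_*$, consider the event
$$V\le c_*b,\qquad0<-\varsigma U\le c_*r,\qquad\varsigma w^TZ\ge c\,\mathrm{sd}(w^TZ),\qquad\varsigma N'\ge0 .$$
Its probability is $\gtrsim b\cdot(r/b)=r$. On this event $|N|\lesssim c_*$, and hence $\varsigma f(Y)\ge c-Cc_*\ge2c_*$.

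The slab $\{|U|\le c_*r\}$ has probability of order $r$. Within it, each set $\{Uf(Y)<0,\ |f(Y)|\ge2c_*\}$ therefore has conditional probability at least $c$. These sets have VC dimension $O(d)$, and $nr\ge\sqrt Kd$. By a binomial tail bound and (F3), outside an event of probability $2e^{-cnr}$, each of them contains at least $cnr$ observations from the slab.

**Step 4: Conclusion.** For $u\ne0$,
$$(u+v)_--u_-=-v1\{u<0\}+(|v|-|u|)_+1\{uv<0\}.$$
By Steps 1–3, uniformly over the $f$ of Step 3, the criterion (2.3) at $\ell^*+rf$ exceeds its value at $\ell^*$ by at least
$$cr^2-Cr(\sqrt{bd/n}+b\eta).$$
This is positive for $r=C'(\sqrt{bd/n}+b\eta)$. This choice satisfies $r\le b$, because $K$ is large and $\eta$ is small. By convexity, minimizers exist and lie within $r$ of $\ell^*$.

Our hypothesis gives $bd^3\lesssim n$, so $b\eta\lesssim\sqrt{bd/n}$. A union bound over $j$ completes the proof. ∎

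### A.4 Proof of Theorem 4.2

**Part (i).** We may assume $\varepsilon_n\le c$, since otherwise the claim is trivial. For $\sigma\le1$, combine Theorem 4.1, (A.1) and Lemma A.1. For $\sigma>1$ we have $n\ge C\sigma^6d^3$. Theorem 3.1 then gives $\eta\lesssim\sigma^3\sqrt{d/n}$, and Lemma A.1 applies again.

**Part (ii).** We construct a family of simplices and prove the three terms of the bound separately.

**Step 1: The family.** Identify $\mathbb R^d$ with $\{x\in\mathbb R^m:\mathbf 1^Tx=m\}$, and let $\Sigma$ be $\sigma^2/4$ times the identity on $\mathbf 1^\perp$. Let $e_k$ be the coordinate vectors. Put $w_p=e_{2p-1}-e_{2p}$ for $p\le\lfloor m/2\rfloor$, and $M=\binom{\lfloor m/2\rfloor}2\asymp m^2$. For $\omega\in\{\pm1\}^M$ and $r\le c/m$, define
$$A_\omega=\frac r{\sqrt m}\sum_{p<q}\omega_{pq}(w_pw_q^T-w_qw_p^T),\qquad S_\omega=\{x:B_\omega x\ge0\}.$$
We take $B_\omega=I+A_\omega$ in Steps 2 and 3, and $B_\omega=\exp A_\omega$ in Step 4. In both cases $B_\omega\mathbf 1=B_\omega^T\mathbf 1=\mathbf 1$ and $\|B_\omega-I\|\lesssim r\sqrt m$. Assumption 1 therefore holds.

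The rows of $B_{\omega'}B_\omega^{-1}-I$ differ by $O(r^2\sqrt m)$ from those of $A_{\omega'}-A_\omega$, which has zero diagonal. If $\omega$ and $\omega'$ differ in at least $M/10$ places, the row norms of $A_{\omega'}-A_\omega$ sum to at least $cmr$. Lemma A.1 then gives $\mathrm{TV}(S_\omega,S_{\omega'})\gtrsim mr$.

Let $\omega$ be uniform, and let $\omega^*$ index the member of the family closest to $S^*$. A lower bound of order $mr$ follows once we show that
$$\mathbb P(\omega^*\text{ and }\omega\text{ differ in at least }M/10\text{ places})\ge1/3.\tag{A.6}$$
By Assouad's lemma, it suffices that changing one sign changes the law of the sample by at most $0.1$ in total variation. The expected number of errors is then at least $0.45M$, which implies (A.6).

**Step 2: The term $d^2/n$.** Take $r=c\min(m/n,1/m)$. For $m<8$, the sufficient condition just stated follows from Lemma A.1.

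For $m\ge8$, reveal $Z=B_\omega^{-1}E$, from which $Y$ can be generated through $X=mZ/\mathbf 1^TZ$. Let $\Pi$ be the product law with marginal density $(1+r)^{-1}e^{-z_+-z_-/r}$. The Kullback–Leibler divergence of the law of $Z$ from $\Pi$ equals
$$\log\det B_\omega+m\log(1+r)+(1+1/r)\sum_j\mathbb E(Z_j)_- .$$
In the notation of Lemma A.1 with $\Delta=B_\omega^{-1}-I$, we have $\mathbb E(Z_j)_-\lesssim\mathbb EW_j^2\lesssim r^2$. The divergence is thus $O(mr)$, and the mutual information between $\omega$ and the sample is at most $Cnmr$.

A Hamming ball of radius $M/10$ has uniform measure at most $e^{-0.32M}$. Fano's inequality bounds the probability of the complement of the event in (A.6) by
$$\frac{Cnmr+\log2}{0.32M}\le\frac23,$$
since $M\ge6$ and $c$ is small.

**Step 3: The term $(d^3\sigma/n)^{1/2}$.** Consider first a uniform law on an interval of length of order $h$, convolved with $N(0,s^2)$. Suppose its endpoints move by at most $\delta$, while the length stays of order $h$. We claim that the squared Hellinger distance is
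$$O\{\delta^2/(sh)\}.\tag{A.7}$$

If $h\le Cs$, coupling the two uniform variables gives the bound $O(\delta^2/s^2)$, which suffices. Otherwise, let $\pi$ be the convolved density and $\varphi_s$ the normal density centered at an endpoint $\alpha$. The Fisher information for that endpoint is $\lesssim h^{-2}\int\varphi_s^2/\pi$. Since $\pi(y)\gtrsim(s/h)\varphi_s(y)e^{-|y-\alpha|/s}$, this information is $O\{1/(sh)\}$. Integrating along the linear path proves (A.7).

A sign change consists of two updates of the form $B'=B+awv^T$, where $w=w_p$, $v=w_q$ and $|a|=2r/\sqrt m$. Let $z=mE/\mathbf 1^TE$. Under $B$, the vector $BX$ has the law of $z$. Under $B'$, it has the law of $z-a(\bar v^Tz)w$, where $\bar v^T=v^TB'^{-1}$ has bounded norm and $\bar v^T\mathbf 1=0$.

By data processing, we may remove all noise except a component along $w$ of standard deviation $s\asymp\sigma$. The projection $z_\perp$ orthogonal to $w$ is then observed, and has the same law under both hypotheses. Given $z_\perp$, the coefficient of $w$ in $z$ is uniform on $[-h,h]$, where $h=(z_{2p-1}+z_{2p})/2$. The update moves the endpoints by $O\{|a|(|\bar v^Tz_\perp|+h)\}$ and multiplies the length by $1+O(a)$.

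The variables $h$ and $\bar v^Tz_\perp$ have bounded moments of each fixed order, by (F1). Also $\mathbb Eh^{-3/2}\lesssim1$, because $2h\sim m\,\mathrm{Beta}(2,m-2)$. By (A.7) and Hölder's inequality, the squared Hellinger distance for one observation is $O\{r^2/(m\sigma)\}$. Hence (A.6) holds with $r=c\min(\sqrt{m\sigma/n},1/m)$.

**Step 4: The term $(d^3\sigma^6/n)^{1/2}$.** The hypotheses are now rotations of one another, and the noise is rotation invariant. Put
$$x=mE/\mathbf 1^TE,\qquad z=x-\mathbf 1,\qquad J=\mathrm{diag}(x)-xx^T/m .$$
Integration by parts on the simplex gives $\mathbb E\,z^T\Psi(z)=\mathbb E\,\mathrm{tr}(J\,D\Psi)$ for smooth vector fields $\Psi$.

Let $A$ be antisymmetric with $A\mathbf 1=0$. For a bounded test function $f$, let $F(z)=\mathbb E_\xi f(z+\xi)$, extended to be constant along $\mathbf 1$. Put $G=A^T\nabla^2F$. The derivative of $\mathbb EF(e^{tA}z)$ at $t=0$ is
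$$\Lambda=\mathbb E\,\mathrm{tr}(JG)=\mathbb E\sum_jz_jG_{jj}-\frac1m\mathbb E\,z^TGz,$$
because $\mathrm{tr}\,G=0$ and $G\mathbf 1=G^T\mathbf 1=0$. Integrating both terms by parts once more gives
$$(1+1/m)\Lambda=\mathbb E\langle\nabla^3F,\Xi\rangle,\qquad\Xi=\sum_jJe_j\otimes Ae_j\otimes(e_j-z/m).$$

Since $|Je_j|\le2x_j$, the Frobenius norms satisfy
$$\mathbb E\|\Xi\|_F^2\lesssim\sum_j|Ae_j|^2\,\mathbb Ex_j^2+m^{-2}\|A\|_F^2\,\mathbb E(\|J\|_F^2|z|^2)\lesssim\|A\|_F^2 .$$
Three Gaussian integrations by parts and the Cauchy–Schwarz inequality now give
$$|\Lambda|\lesssim\sigma^{-3}\|A\|_F\{\mathbb Ef(z+\xi)^2\}^{1/2}.$$
The Fisher information in direction $A$ is therefore $O(\|A\|_F^2/\sigma^6)$.

On antisymmetric matrices, the differential of the exponential map does not increase the Frobenius norm. So one sign change costs $O\{r^2/(m\sigma^6)\}$ in squared Hellinger distance. Hence (A.6) holds with $r=c\min(\sigma^3\sqrt{m/n},1/m)$. Taking the largest of the three bounds proves (ii). ∎

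### A.5 Proof of Theorem 5.1

Let $P_n$ be the convex hull of the data, and put $\eta_n=\sqrt{d/n}\,\log n$. The main task is to show that $P_n$ has only one supporting hyperplane near each $c_j$.

By (F1) and (F3), w.p.a.1 $P_n$ contains a ball of constant radius about $\mu$ in standard coordinates. Consequently,
$$\|f\|\lesssim f(\mu)\quad\text{for every affine }f\text{ with }f\ge0\text{ on }P_n.\tag{A.8}$$

Fix $j$. Multiply each $\ell(X_i)/m$ by an independent Gamma variable with shape $m$. This produces vectors with independent standard exponential entries. Denote the $j$th entry by $h_i$ and the remaining entries by $x_i\in\mathbb R^d$. The function $\ell_j-\beta^T\ell_{-j}$ is nonnegative on $P_n$ exactly when $\beta$ is feasible for
$$\mathrm{LP}(q):\qquad\text{maximize }q^T\beta\quad\text{subject to }\beta^Tx_i\le h_i,\quad i\le n .$$
In Steps 1–3, every exceptional event has probability $o(1/m)$, so the conclusions hold for all $j$ together.

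**Step 1: Localization.** Put $\|\beta\|_*=|\beta|+|\mathbf 1^T\beta|$. By (F1), there is a constant $c_0$ such that
$$\mathbb P(\beta^Tx_i\ge c_0\|\beta\|_*)\ge c_0\quad\text{whenever }\mathbf 1^T\beta\ge-c_0\|\beta\|_* .$$
At least $(d\log n)/4$ indices have $h_i\le d\log n/n$. Applying (F3) to their $x_i$ gives
$$\beta\text{ feasible and }\mathbf 1^T\beta\ge-c_0\|\beta\|_*\quad\Longrightarrow\quad\|\beta\|_*\le R:=\frac{d\log n}{c_0n}.\tag{A.9}$$
Zero is feasible. Hence, for $|q-\mathbf 1|\le c_0$, maximizers exist and satisfy $\|\beta\|_*\le R$.

We may assume $\max_i|x_i|_\infty\le3\log n$. Put $\tau=3R\sqrt d\log n$ and $I=\{i:h_i\le\tau\}$, so that $|I|\le2n\tau$ outside an exceptional event. The proof of (A.9) used only constraints in $I$, and the other constraints hold automatically when $|\beta|\le R$. Deleting them does not change the maximizers for $|q-\mathbf 1|\le c_0$.

**Step 2: The maximizers move little.** We randomize the objective, an idea familiar from isolation arguments in smoothed analysis (Beier and Vöcking, 2006). Put
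$$\delta=\frac1{d\log n},\qquad\rho=\frac\delta{\sqrt{dn\tau}},\qquad s=4\sqrt d\,\eta_n,\qquad\Gamma=\frac\delta{7nd\log n}.$$
Let $v(q)$ be the value of the program restricted to $I$. It is convex and $R$-Lipschitz on $|q-\mathbf 1|\le c_0$. Draw $q^\circ$ uniformly from $[1-\rho,1+\rho]^d$, and set
$$H=\sum_{k=1}^d\{v(q^\circ+se_k)+v(q^\circ-se_k)-2v(q^\circ)\}.$$
Along each coordinate line, the derivative of $v$ has total variation at most $2R$. Averaging over $q^\circ$ therefore gives $\mathbb E_{q^\circ}H\le dRs^2/\rho$.

Let $\beta$ be a maximizer at $q^\circ$. The convex function $y\mapsto v(q^\circ+y)-v(q^\circ)-\beta^Ty$ lies between $0$ and $H$ on $|y|_1\le s$. Maximizers are subgradients of $v$. So every maximizer for an objective within $\ell_1$ distance $s/2$ of $q^\circ$ is within $\ell_\infty$ distance $2H/s$ of $\beta$.

By Markov's inequality, these maximizers form a set of $\ell_\infty$ diameter at most $\Gamma$, except with probability
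$$O\Big(\frac{dRs}{\rho\Gamma}\Big)=O\{d^{29/4}n^{-1/2}(\log n)^C\}=o(1/m).$$

It remains to remove the randomization. Let $D=\mathrm{diag}(q^\circ)$. Given $q^\circ$ and the $h_i$, Pinsker's inequality shows that $(x_i)_{i\in I}$ and $(Dx_i)_{i\in I}$ are within total variation distance $C\rho\sqrt{d|I|}=O(\delta)$. The conclusion above therefore also holds for the data $Dx_i$.

The program with data $Dx_i$ and objective $Dq$ is the original program with objective $q$, in the variable $D^{-1}\beta$. Thus all maximizers of all the programs $\mathrm{LP}(q)$ with $|q-\mathbf 1|\le\eta_n$ lie within $\ell_\infty$ distance $2\Gamma$ of each other.

**Step 3: The maximizers do not move.** Almost surely the data are in general position. So $\mathrm{LP}(\mathbf 1)$, when bounded, has a unique maximizer $\beta^*$, with exactly $d$ tight constraints.

If constraint $i$ is not tight, $\beta^*$ is also the unique maximizer without it. That leave-one-out solution is independent of $(h_i,x_i)$, and $h_i$ has density at most one. By a union bound, all positive slacks exceed $\delta/n$, except with probability $\delta$.

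Since $2\Gamma|x_i|_1<\delta/n$, no other constraint is tight at any maximizer from Step 2. Each set of maximizers is a polytope whose vertices have at least $d$ tight constraints. It must therefore equal $\{\beta^*\}$. Define the hyperplane
$$\mathcal H_j=\{\ell_j=\beta^{*T}\ell_{-j}\}.$$

Now let $f\ge0$ on $P_n$, with $f(\mu)=1$ and $f(p)=0$ at some $p\in P_n$ such that $|p-c_j|_\Omega\le\eta_n$. By (A.8), the coefficient of $\ell_j$ in $f$ is
$$f(\mu)-(d/m)f(c_j)=1+O(\eta_n)>0 .$$
So $f$ is a positive multiple of $\ell_j-\beta^T\ell_{-j}$ for a feasible $\beta$. Because $p\in P_n$ and $f(p)=0$, this $\beta$ solves $\mathrm{LP}(q)$ for $q=(d/m)\ell_{-j}(p)$. By (2.1), $|q-\mathbf 1|\le\eta_n$. We have proved that, w.p.a.1,
$$\text{every hyperplane supporting }P_n\text{ at a point within }\eta_n\text{ of }c_j\text{ equals }\mathcal H_j.\tag{A.10}$$

**Step 4: The estimator.** Theorem 3.1 with $t=\log n$ gives $\eta=o(\eta_n)$ w.p.a.1. Then $\breve\mu$ is interior to $P_n$, and (2.4) has a solution. Let $\theta$ be its optimal value.

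Feasibility of $\ell_j/\ell_j(\breve\mu)$ gives $\theta\le C\eta$. If a feasible $f$ has $f(c_j)\le0$, its coefficient of $\ell_j$ is positive and the associated $\beta$ has $\mathbf 1^T\beta\ge0$. By (A.8) and (A.9), $f(c_j)\ge-CR$. Thus $|\theta|\lesssim\eta+R$.

Every affine function that is nonnegative on $P_n$ is nonnegative at
$$p=(\breve c_j-\theta\breve\mu)/(1-\theta),$$
so $p\in P_n$. Moreover $\tilde\ell_j(p)=0$ and $|p-c_j|_\Omega=o(\eta_n)$. By (A.10), $\{\tilde\ell_j=0\}=\mathcal H_j$.

**Step 5: The likelihood estimators.** Let $S'$ be any simplex containing the data with $\mathrm{vol}\,S'\le\mathrm{vol}\,S$. Applying (F3) to halfspaces gives, w.p.a.1 and uniformly over such $S'$,
$$\nu:=\mathrm{TV}(S,S')=\mathbb P(X\notin S')\lesssim d^2\log n/n .$$
By (F1) and Hölder's inequality, the moment forms of $S$ and $S'$ up to order three differ by $O(\nu^{3/4})$ in the standard coordinates of $S$. Their cubic forms (2.2) then differ by $O(\nu^{3/4})$, after a rotation.

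Each basis vector of the form for $S'$ has value one and is fixed by the power iteration. By (A.3), it is within $O(\nu^{3/4})$ of some $o_j$, and orthogonality makes this matching one-to-one. The facet centroids of $S'$ can therefore be matched to the $c_j$ with error $O(\nu^{3/4})=o(\eta_n)$.

Next, a facet that minimizes the volume with the other facets fixed has its centroid in $P_n$ (Klee, 1986). To see this, take coordinates in which the fixed facets bound the positive orthant and the free facet is $w^Ty=1$. The volume is proportional to $1/\prod_kw_k$, and the centroid is $p=(1/(dw_k))_k$. The Karush–Kuhn–Tucker conditions express $p$ as a nonnegative combination of data points on that facet. The weights sum to one because $w^Tp=1$.

A minimum-volume simplex exists by compactness, and both observations apply to all its facets. By (A.10), its facet hyperplanes are the $\mathcal H_j$. This proves (ii).

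For the $j$th oracle simplex, the facet in $\{\ell_k=0\}$ must be matched to $c_k$, since $\ell_k(c_l)=m/d$ for $l\ne k$. Its free facet is therefore matched to $c_j$ and lies in $\mathcal H_j$. This proves (i).

**Step 6: The limit law.** We use the exchangeability argument of Efron (1965), as developed by Campi and Garatti (2008). Fix $d$, and put $k_0=d(d+1)$.

The probability that some observation has two exponential coordinates below $\tau$ is $O(n\tau^2)=o(1)$. So, w.p.a.1, the $m$ programs $\mathrm{LP}(\mathbf 1)$ have $k_0$ distinct tight observations in total. By (ii), w.p.a.1 $\mathrm{TV}(\tilde S,S)$ equals the missing mass $V_n=\mathbb P(X\notin\tilde S\mid\tilde S)$.

Add $k=\lfloor un\rfloor$ new observations, where $u>0$. Up to events of probability $o(1)$, they all lie in $\tilde S$ exactly when the $k_0$ tight observations of the enlarged sample are among the first $n$. By exchangeability,
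$$\mathbb E(1-V_n)^k=\binom n{k_0}\Big/\binom{n+k}{k_0}+o(1)\longrightarrow(1+u)^{-k_0}.$$
The continuity theorem for Laplace transforms shows that $-n\log(1-V_n)$ converges to the stated Gamma law. The same is then true of $nV_n$, which proves (iii). ∎
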